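# The Swiss cheese picture and sharp lower deviations for the range of a random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We condition simple random walk on $\mathbb Z^d$, $d\ge3$, to visit at most $bn$ sites in $n$ steps. For every $b$ below the typical value, we prove that the variational problem of van den Berg, Bolthausen and den Hollander has a unique minimizer $\varphi_b$ up to translation, and that the range converges locally to random interlacements of intensity $\varphi_b^2$. For $d\ge4$ we find the exact exponential rate of the lower tail for all deviations $\sqrt n\ll\zeta\ll n$, including the crossover, where a folded region appears discontinuously. In dimension four the folded region is an Aubin–Talenti bubble of vanishing density.

## 1. Introduction

Let $(S_k)$ be simple random walk on $\mathbb Z^d$, $d\ge 3$, started at $0$, and let $\gamma$ be its probability of never returning to $0$. Write
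$$R_n=\{S_0,\dots,S_n\},\qquad \ell(A)=\#\{0\le k<n:S_k\in A\}.$$
Then $|R_n|/n\to\gamma$. For $d\ge4$, $\operatorname{Var}|R_n|\sim\sigma^2n$ with $\sigma>0$, and the central limit theorem holds [JO, JP].

Put $p=d/(d-2)$ and $\Phi(u)=u-1+e^{-u}$. For $f\ge0$ in $\dot H^1=\{f\in L^{2p}(\mathbb R^d):\nabla f\in L^2\}$, let
$$\mathcal E(f)=\frac1{2d}\int|\nabla f|^2,\qquad M(f)=\int f^2,\qquad F(f)=\int\Phi(\gamma f^2).$$
Define, for $0<b<\gamma$ and for $d\ge4$ respectively,
$$I(b)=\inf\{\mathcal E(f):M(f)\le1,\ F(f)\ge\gamma-b\},\qquad \kappa=\inf_{f\neq0}\frac{\mathcal E(f)}{F(f)^{1/p}} .$$
Requiring $M(f)=1$ does not change $I(b)$: replace $f$ by $\sqrt{f^2+g^2}$ with $g$ very spread out. The constraint then takes its usual form $\int(1-e^{-\gamma f^2})\le b$.

### 1.1 Previous results

**Large deviations.** Van den Berg, Bolthausen and den Hollander [BBH] proved the Wiener sausage version of
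$$\lim_{n\to\infty} n^{-1/p}\log\mathbb P(|R_n|\le bn)=-I(b),\qquad 0<b<\gamma,\tag{1.1}$$
and Phetpradap [Ph] proved (1.1). We use only its lower bound.

**The conditioned walk.** The heuristic *Swiss cheese picture* of [BBH] says that the conditioned range fills a region of diameter $n^{1/d}$ with a density prescribed by a minimizer, leaving holes of size one. Its local structure is conjectured to be that of Sznitman's random interlacements [Sz1]; see [AS2, AS4, EP, Sz2].

Asselah and Schapira [AS1, AS2] showed that part of the walk folds into a ball-like set. Erhard and Poisat [EP] proved uniqueness of the minimizer for almost every $b<\gamma$ when $d=3$, and for almost every $b<2\gamma/d$ when $d\ge4$. For these $b$ they proved convergence of the occupation measure of a skeleton of the walk. They left the other values of $b$, and the link with interlacements, open. Interlacements are known to describe explicitly tilted or confined walks [CN, Bo], and to determine the cost of certain increasing events in a fixed box [Sz2, CN].

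**Moderate deviations.** Let
$$E_n=\{|R_n|\le\mathbb E|R_n|-\zeta\},\qquad \sqrt n\ll\zeta=\zeta_n\ll n .$$
Chen [Ch] found the rate in $d=3$, away from the crossover. For $d\ge5$, [AS2] gives the Gaussian rate below $n^{d/(d+2)}$ and the order $\zeta^{1-2/d}$ above it, with logarithmic gaps on both sides. For $d=4$, the bounds stated in [AS2] differ by a factor $\log(n/\zeta)$ in the exponent. That paper asks for the removal of this factor and, above all, for the optimal scenario.

### 1.2 Results

For finite $K\subset\mathbb Z^d$, let $e_K(x)=1_K(x)\mathbb P_x(S_k\notin K\ \forall k\ge1)$ and $\operatorname{cap}(K)=\sum_x e_K(x)$. The interlacement set $\mathcal I^u$ is the random subset of $\mathbb Z^d$ with $\mathbb P(\mathcal I^u\cap K=\emptyset)=e^{-u\operatorname{cap}(K)}$.

**Definition.** Under a sequence of conditioned laws, the walk is *a Swiss cheese of shape $\varphi$ at scale $N=N_n$* if there are random centres $Z_n\in\mathbb Z^d$ such that, in probability,
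$$N^{-d}\sum_x g\Big(\frac{x-Z_n}N\Big)\ell(x)\to\int g\varphi^2,$$
$$N^{-d}\sum_x g\Big(\frac{x-Z_n}N\Big)\Psi(R_n-x)\to\int g(y)\,\mathbb E\big[\Psi(\mathcal I^{\varphi(y)^2})\big]\,dy,$$
for every $g\in C_c(\mathbb R^d)$ and every function $\Psi$ of subsets of $\mathbb Z^d$ that depends on finitely many sites.

**Theorem 1.** *Let $d\ge3$ and $0<b<\gamma$.*

*(a) $I(b)$ has a minimizer $\varphi_b$, unique up to translation. If $d\le4$, its mass $M(\varphi_b)$ is $1$. If $d\ge5$, its mass is $\min\{1,(\gamma-b)/(\gamma-b_c)\}$ for a constant $b_c\in(0,\gamma)$.*

*(b) Conditioned on $|R_n|\le bn$, the walk is a Swiss cheese of shape $\varphi_b$ at scale $n^{1/d}$.*

**Theorem 2.** *Let $d\ge4$ and $\sqrt n\ll\zeta\ll n$. Then*
$$-\log\mathbb P(E_n)\sim\min_{0\le y\le\zeta}\Big\{\frac{(\zeta-y)^2}{2\sigma^2n}+\kappa\, y^{1-2/d}\Big\}.$$
*For $d=4$, $\kappa=\pi/(\gamma\sqrt3)$. In particular, if $d=4$ and $n^{2/3}\ll\zeta\ll n$, then*
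$$\mathbb P(E_n)=\exp\Big(-(1+o(1))\frac\pi\gamma\sqrt{\zeta/3}\Big).$$

The minimum equals $\kappa\zeta^{1/p}J(\alpha_n)$, where
$$\alpha_n=\frac{\zeta^{1+2/d}}{2\sigma^2\kappa n},\qquad J(\alpha)=\min_{0\le x\le1}\{\alpha(1-x)^2+x^{1/p}\}.$$
The function in braces has at most one local minimum in $(0,1]$. It lies below its value at $0$ exactly when $\alpha>x^{-2/d}/(2-x)$. Set
$$\alpha_c=\frac{d+2}{2d}\Big(\frac{d+2}4\Big)^{2/d}.$$
For $\alpha\ne\alpha_c$ the minimizer $x_\alpha$ is therefore unique. It equals $0$ for $\alpha<\alpha_c$ and exceeds $4/(d+2)$ for $\alpha>\alpha_c$. Put $x_\infty=J(\infty)=1$.

**Theorem 3.** *Let $d\ge4$, $\sqrt n\ll\zeta\ll n$ and $\alpha_n\to\alpha\in[0,\infty]$. Condition on $E_n$. All limits below are in probability.*

*(a) If $\alpha<\alpha_c$, the walk does not fold: $\ell(Q)=o(\zeta^{1-2/d}s^2)$, uniformly over cubes $Q$ of side $s\ge\zeta^{1/d}$.*

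*(b) If $\alpha>\alpha_c$ and $d\ge5$, the walk is a Swiss cheese of shape $\varphi_*$ at scale $(x_\alpha\zeta)^{1/d}$. Here $\varphi_*$ is the optimizer for $\kappa$ with $F(\varphi_*)=1$, which is unique up to translation.*

*(c) If $\alpha>\alpha_c$ and $d=4$, there are random centres $Z_n$ and scales $\lambda_n$ such that $\varrho_n=\sqrt{x_\alpha\zeta}/\lambda_n^2$ satisfies $\zeta/n\ll\varrho_n\ll1$, and for every $g\in C_c(\mathbb R^4)$,*
$$\frac1{\varrho_n\lambda_n^4}\sum_xg\Big(\frac{x-Z_n}{\lambda_n}\Big)\ell(x)\to\frac{\sqrt{12}}{\pi\gamma}\int\frac{g(y)\,dy}{(1+|y|^2)^2}.$$

So the folding density in $d=4$ lies strictly between the densities $\zeta/n$ and $1$ found in [AS2] for $d=3$ and $d\ge5$. We do not determine the exact order of $\varrho_n$ or the law of the centres.

The main tool is the following non-asymptotic form of the Donsker–Varadhan upper bound. It holds on all scales at once. Write $s_Q$ for the side of a lattice cube $Q$, $f(A)=\sum_{x\in A}f(x)$, and $D=[-n,n]^d\cap\mathbb Z^d$. For lattice functions, $M$ and $F$ are defined by sums, and $\mathcal E(f)=\langle f,(1-\mathsf P)f\rangle$, where $\mathsf P$ is the transition operator.

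**Theorem 4.** *There is $C_0=C_0(d)$ such that the following holds for $n\ge2$, $0<\varepsilon\le1/2$ and $t\ge0$. With probability at least $1-e^{-t}$, there is $\phi\ge0$ supported in $D$ with*
$$M(\phi)=n,\qquad(1-\varepsilon)\mathcal E(\phi)\le t+C_0\log n,$$
$$|\ell(Q)-\phi^2(Q)|\le\varepsilon\phi^2(Q)+C_0\varepsilon^{-2}(\log n)^2s_Q^2\quad\text{for every cube }Q.$$

We prove Theorem 4 in §2. In §§3–4, a martingale identity gives $\gamma n-|R_n|\approx\Gamma+F(\phi)$, where $\Gamma$ is a sum of independent short-time terms. The same identity produces interlacements in §5. Section 6 treats the variational problems, and §§7–8 finish the proofs.

**Conventions.** Constants $c,C$ depend on $d$ and on explicitly fixed parameters. Lattice distances use the sup norm, and $|\nabla f|(x)=\max_{y\sim x}|f(y)-f(x)|$. The Green function satisfies $G(x)\asymp(1+|x|)^{2-d}$. Its first and second differences are $O((1+|x|)^{1-d})$ and $O((1+|x|)^{-d})$ [LL, Theorem 4.3.1]. The Sobolev and Hölder inequalities give
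$$\|f\|_{2p}^2\le C\mathcal E(f),\qquad f^2(A)\le C|A|^{2/d}\mathcal E(f).\tag{1.2}$$

## 2. Proof of Theorem 4

We take a union bound over integer combinations of cubes, extend it to real combinations by random rounding, and dualize. The rounding is inspired by the extraction of sparse subsets in [AS2, AS3] and by spectral sparsification [SS].

**Step 1: integer potentials.** Let $\Sigma$ be the set of nonnegative functions on $D$ with sum $n$. For $V:D\to\mathbb R$, put
$$\mathcal L(V)=\max_{m\in\Sigma}\{\langle V,m\rangle-\mathcal E(\sqrt m)\}.$$
Let $\mathsf P_D$ be the restriction of $\mathsf P$ to $D$. By Perron–Frobenius and Jensen's inequality,
$$\|e^{V/2}\mathsf P_De^{V/2}\|=\max_{f\ge0,\ \|f\|_2=1}\frac{1-\mathcal E(f)}{\langle f^2,e^{-V}\rangle}\le e^{\mathcal L(V)/n}.$$
Also $\mathcal L(V)/n\ge-\|V\|_\infty-1$. Hence
$$\mathbb Ee^{\langle V,\ell\rangle}=\big\langle e^{V/2}\delta_0,(e^{V/2}\mathsf P_De^{V/2})^{n-1}e^{V/2}\big\rangle\le|D|^{1/2}e^{\mathcal L(V)+2\|V\|_\infty+1}.$$

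Let $\mathcal Q$ be the set of cubes of side at most $2n+1$ that meet $D$. Then $|\mathcal Q|\le Cn^{d+1}$. It suffices to treat these cubes, since a larger cube meeting $D$ has the same intersection with $D$ as one of them. Set $\theta=c_1\varepsilon^2/\log n\le 1$, with $c_1$ small, and for $v\in\mathbb R^{\mathcal Q}$ let
$$V_v=\theta\sum_Qv_Qs_Q^{-2}1_Q.$$
We have $\|V_v\|_\infty\le\|v\|_1$. By Markov's inequality and a union bound, there is $C_1$ such that, with probability at least $1-e^{-t}$,
$$\langle V_\xi,\ell\rangle\le\mathcal L(V_\xi)+t+C_1(1+\|\xi\|_1)\log n\quad\text{for all }\xi\in\mathbb Z^{\mathcal Q}.\tag{2.1}$$
Fix a path satisfying (2.1).

**Step 2: rounding.** Given $v\in\mathbb R^{\mathcal Q}$, take independent $\xi_Q\in\{\lfloor v_Q\rfloor,\lceil v_Q\rceil\}$ with means $v_Q$. Then $\mathbb E|\xi_Q|=|v_Q|$ and $\operatorname{Var}\xi_Q\le|v_Q|$. By (1.2), the matrices
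$$X_Q=\theta s_Q^{-2}(1-\mathsf P_D)^{-1/2}1_Q(1-\mathsf P_D)^{-1/2}$$
satisfy $0\le X_Q\le C_2\theta$. Put $\beta=\varepsilon/(C_2\theta)$ and $Z_Q=\beta(\xi_Q-v_Q-\varepsilon|v_Q|)X_Q$. Since $e^z\le1+z+z^2$ for $|z|\le1$,
$$\log\mathbb Ee^{Z_Q}\le|v_Q|(\beta^2X_Q^2-\varepsilon\beta X_Q)\le0.$$
For independent symmetric random matrices, $\mathbb E\operatorname{tr}\exp\sum Z_Q\le\operatorname{tr}\exp\sum\log\mathbb Ee^{Z_Q}$ [Tr, Lemma 3.4]. The right side is at most $|D|$. So, except with probability $|D|e^{-\beta\varepsilon}=|D|n^{-1/(c_1C_2)}$, we have $\sum Z_Q\le\beta\varepsilon$. This implies
$$\langle V_\xi,m\rangle\le\langle V_v+\varepsilon V_{|v|},m\rangle+\varepsilon\mathcal E(\sqrt m)\quad\text{for all }m\in\Sigma.\tag{2.2}$$

The variable $\langle V_\xi,\ell\rangle-C_1\|\xi\|_1\log n$ is always within $Cn^{d+2}$ of its mean. If $c_1$ is small enough, some realization therefore satisfies (2.2) and makes this variable at least its mean minus $1$. Inserting this realization in (2.1) gives $\max_{m\in\Sigma}\Omega(v,m)\ge-t-C\log n$, where
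$$\Omega(v,m)=\langle V_v,m-\ell\rangle+\varepsilon\langle V_{|v|},m\rangle+C_1\|v\|_1\log n-(1-\varepsilon)\mathcal E(\sqrt m).$$

**Step 3: duality.** The function $\Omega$ is continuous, convex in $v$ and concave in $m$, and $\Sigma$ is compact and convex. By the minimax theorem, a single $m\in\Sigma$ satisfies $\Omega(v,m)\ge-t-C\log n$ for all $v$. Take $\phi=\sqrt m$. The choice $v=0$ gives the energy bound. Sending one coordinate $v_Q$ to $\pm\infty$ gives
$$|m(Q)-\ell(Q)|\le\varepsilon m(Q)+C_1\theta^{-1}s_Q^2\log n.\qquad\square$$

## 3. Profiles and partitions

From now on $n$ is large, and
$$\eta=(\log n)^{-4d},\quad\varepsilon=\eta^2,\quad\Lambda=\eta^{-5},\quad r=\Lambda^3,\quad T=\lceil r^{d+3}\rceil .$$
The symbol $\Pi$ denotes a fixed power of $\log n$ that may change from line to line.

A *profile* of the path is a function $\phi\ge0$ supported in $D$, with $M(\phi)=n$ and
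$$|\ell(Q)-\phi^2(Q)|\le\varepsilon\phi^2(Q)+\Lambda s_Q^2\quad\text{for all cubes }Q.$$
Let $\mathcal H$ be the least energy of a profile, or $\infty$ if there is none. By Theorem 4,
$$\mathbb P(\mathcal H>t)\le n^{C_0}e^{-(1-\varepsilon)t}.\tag{3.1}$$

We fix a deterministic level $H\ge\Lambda$. **When $d=3$ we also require $H^3\ge n$.** Put $L=H^{1/(d-2)}$, so that $H^p=L^d$. By Young's inequality, $\Pi L^a\le\eta L^{a'}+\Pi$ for fixed $a<a'$; we use this without comment. If $\mathcal H\le H$, then (1.2) gives
$$\ell(Q)\le CHs_Q^2\quad\text{for all cubes }Q.\tag{3.2}$$

Fix a cube $D^*\supset D$ whose side is a power of $2$ and at most $8n$. Dyadic cubes are obtained from $D^*$ by repeated halving. Given $\phi$ with $\mathcal E(\phi)\le H$, let $\mathcal E_Q(\phi)$ be the part of its energy carried by edges inside $Q$. Call a dyadic cube $Q$ *heavy* if $s_Q>1$ and
$$\mathcal E_Q(\phi)>\eta H\quad\text{or}\quad\phi^{2p}(Q)>\eta H^p.$$
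Each generation has at most $C/\eta$ heavy cubes.

A partition $\mathcal P$ of $D^*$ into dyadic *cells* is *adapted* to $\phi$ if it has at most $\eta^{-1}\log^2n$ cells and none is heavy. Splitting heavy cubes repeatedly produces one with at most $C\eta^{-1}\log n$ cells. A common refinement gives a partition adapted to two given functions. Put
$$F_{\mathcal P}=\sum_{B\in\mathcal P}|B|\,\Phi\big(\gamma\ell(B)/|B|\big).$$

**Lemma 5.** *If $\phi$ is a profile with $\mathcal E(\phi)\le H$ and $\mathcal P$ is adapted to it, then $|F(\phi)-F_{\mathcal P}|\le C\eta^{1/d}L^d+\Pi$.*

*Proof.* On each cell $B$ put $\phi_1=(\phi^2(B)/|B|)^{1/2}$ and $\phi_2=(\ell(B)/|B|)^{1/2}$, so that $F_{\mathcal P}=F(\phi_2)$. Let $\bar\phi$ be the mean of $\phi$ on $B$. The Poincaré–Sobolev inequality gives $\|\phi-\bar\phi\|^2_{\ell^{2p}(B)}\le C\mathcal E_B(\phi)$. Also, $|\phi_1-\bar\phi|$ is at most the quadratic mean of $\phi-\bar\phi$ on $B$. Hence
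$$\|\phi-\phi_1\|_{2p}^{2p}\le C\sum_B\mathcal E_B(\phi)^p\le C\eta^{p-1}H^p.\tag{3.3}$$
On $B$ we have $|\phi_1-\phi_2|^2\le|\phi_1^2-\phi_2^2|\le C(\varepsilon H+\Lambda)s_B^{2-d}$. Since $p(d-2)=d$,
$$\|\phi_1-\phi_2\|_{2p}^{2p}\le C|\mathcal P|(\varepsilon H+\Lambda)^p\le C\eta^{p-1}H^p+\Pi.\tag{3.4}$$
As $(p-1)/(2p)=1/d$, we get $\|\phi-\phi_2\|_{2p}\le C\eta^{1/d}H^{1/2}+\Pi$.

The derivative of $u\mapsto\Phi(\gamma u^2)$ is at most $2\min(u,u^3)$. With $g=\max(\phi,\phi_2)$ and $q=2d/(d+2)$, Hölder's inequality gives
$$|F(\phi)-F(\phi_2)|\le2\|\phi-\phi_2\|_{2p}\|\min(g,g^3)\|_q.$$
For $d\ge4$, use $\min(g,g^3)^q\le g^{2p}$. For $d=3$, use $\min(g,g^3)^q\le g^2$ and $n\le H^p$. In both cases the last norm is at most $CH^{p-1/2}+\Pi$, and the lemma follows. $\square$

To pass to the continuum, let $\tilde\phi$ be the multilinear interpolation of $\phi$. Suppose $\mathcal E(\phi)\le H$. Then
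$$\begin{gathered}\mathcal E(\tilde\phi)\le\mathcal E(\phi),\qquad M(\tilde\phi)\le M(\phi),\qquad\|\tilde\phi-\phi(\lfloor\cdot\rfloor)\|_2^2\le CH,\\ |F(\tilde\phi)-F(\phi)|\le CH^{(p+1)/2}=o(L^d).\end{gathered}\tag{3.5}$$
The first three bounds follow from convexity on each unit cube. The last follows from the third, Cauchy–Schwarz and $\min(u,u^3)^2\le u^{2p}$.

## 4. The range as a function of the profile

Let $(\mathcal F_k)$ be the natural filtration, and write $\partial_kf=f(S_{k+1})-\mathsf Pf(S_k)$. If the random functions $f_k$ are $\mathcal F_k$-measurable, the $\partial_kf_k$ are martingale differences bounded by $2|\nabla f_k|(S_k)$. The Azuma–Hoeffding supermartingale gives, for deterministic $v>0$,
$$\mathbb P\Big(\Big|\sum_{k<n}\partial_kf_k\Big|\ge4\sqrt{vH},\ \ \sum_{k<n}|\nabla f_k|(S_k)^2\le v\Big)\le2e^{-2H}.\tag{4.1}$$

### 4.1 A pathwise identity

For a cube $B$ and a set $A$, put
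$$\rho_B(A)=1_{A\cap B}-\frac{|A\cap B|}{|B|}1_B.$$
Fix a finite nonempty $K$. Let $h_K=G*e_K$, which equals $1$ on $K$, and let
$$A_k=R_k-K,\qquad c_k^B=\frac{(e_K*1_B)(S_k)}{|B|}\in[0,1),\qquad w_k^B=\prod_{k<j<n}(1-c^B_j).$$
Thus $x\notin A_k$ means that $R_k$ misses $x+K$.

**Lemma 6.** *For every path,*
$$|B\setminus A_n|-|B|e^{-\sum_{k<n}c^B_k}=\sum_{k<n}w_k^B\,\partial_k\big(h_K*\rho_B(A_k)\big)+O\big(1+\|G*1_{A_n\cap B}\|_\infty\big).$$

*Proof.* Drop the superscript $B$. Put $v_k=|B\setminus A_k|/|B|$, $u_k=h_K*\rho_B(A_k)$ and $U_k=u_k(S_k)$.

If $e_K(S_k-x)\ne0$, then $x\in A_k$. Hence $(1-\mathsf P)u_k(S_k)=|B|c_kv_k$. If $x\in A_{k+1}\setminus A_k$, then $h_K(S_{k+1}-x)=1$. Hence
$$(u_{k+1}-u_k)(S_{k+1})=|B|(v_k-v_{k+1})(1-\beta_k),\qquad\beta_k=\frac{(h_K*1_B)(S_{k+1})}{|B|}\le Cs_B^{2-d}.$$
Combining these two facts gives
$$|B|\big(v_{k+1}-(1-c_k)v_k\big)=\partial_ku_k-(U_{k+1}-U_k)-|B|(v_k-v_{k+1})\beta_k.\tag{4.2}$$

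Multiply by $w_k$ and sum over $k<n$. The left side telescopes to $|B|(v_n-v_0\prod_{k<n}(1-c_k))$. Here $|B|(1-v_0)\le|K|$, and
$$0\le e^{-\sum c_k}-\prod(1-c_k)\le2\max c_k\le C/|B|.$$
Since $w_k\in[0,1]$ is monotone in $k$, the last two terms of (4.2) contribute $O(\max_k|U_k|+s_B^{2-d}|A_n\cap B|)$. Finally,
$$|U_k|\le C\|G*1_{A_n\cap B}\|_\infty+Cs_B^{2-d}|A_n\cap B|,$$
and $s_B^{2-d}|A_n\cap B|\le C(G*1_{A_n\cap B})(y)$ for any $y\in B$. $\square$

### 4.2 A bound on the martingale increments

Fix a profile $\phi$ with $\mathcal E(\phi)\le H$ and an adapted partition $\mathcal P$. With $\sup\emptyset=0$, define
$$\mu(x)=\sup\{\phi^2(Q)/|Q|:\ Q\ni x,\ \phi^2(Q)\ge\Lambda s_Q^2\},\qquad\nu=\min(\mu,1).$$
Then
$$\ell(Q)\le2\mu(x)|Q|+3\Lambda s_Q^2\quad\text{for every cube }Q\ni x,\tag{4.3}$$
$$\ell(\{\mu>u\})\le CL^du^{1-p}\quad\text{for every }u>0.\tag{4.4}$$

The first bound is immediate. The second is a maximal version of the folding estimate of [AS2]. To prove it, use Vitali's lemma to find disjoint cubes $Q_i$ with $\phi^2(Q_i)\ge\max(u|Q_i|,\Lambda s_{Q_i}^2)$ whose triples $3Q_i$ cover $\{\mu>u\}$. Let $\mathcal M$ be the uncentred Hardy–Littlewood maximal function of $\phi^2$. Then $\mathcal M\ge u$ on each $Q_i$, and
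$$\ell(3Q_i)\le11\phi^2(3Q_i)\le C\sum_{x\in Q_i}\mathcal M(x).$$
The sum over $i$ is at most $Cu^{1-p}\|\mathcal M\|_p^p\le Cu^{1-p}H^p$, which is (4.4).

**Lemma 7.** *For $A\subset R_{n-1}$, weights $w^B\in[0,1]$ and $x\in D$,*
$$\Big|\nabla G*\sum_{B\in\mathcal P}w^B\rho_B(A)\Big|(x)\le C\log^2n\Big[\Lambda(1+\operatorname{dist}(x,A))^{3-d}+(\eta^{1/d}L+\Lambda)\,\nu(x)^{\frac{d-3}{d-2}}\Big],$$
*where zeroth powers are read as $1$.*

*Proof.* Let $\mathsf E_s$ denote averaging over dyadic cubes of side $s$. Summing over dyadic $s$,
$$\rho_B(A)=\sum_{2\le s\le s_B}(\mathsf E_{s/2}-\mathsf E_s)1_{A\cap B}.$$
Restrict the term of index $s$ to a dyadic cube $Q\subset B$ of side $s$. The restriction has sum zero and is bounded by $2^d|A\cap Q|s^{-d}$. By the difference estimates for $G$, its potential has gradient at most
$$Cs|A\cap Q|(s+\operatorname{dist}(x,Q))^{-d}$$
at $x$. Let $A^s$ be the part of $A$ lying in cells of side at least $s$. The left side in the lemma is then at most $C\sum\tau_{s,t}$, summed over dyadic $2\le s\le t\le8n$, where
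$$\tau_{s,t}=s\,t^{-d}\,|\{y\in A^s:|y-x|\le t\}|.$$

By (4.3) and the trivial volume bound, $\tau_{s,t}\le C(s\nu(x)+\Lambda t^{3-d})$. On the other hand, a dyadic cube $Q$ of side $s\ge2$ inside a cell has $\phi^2(Q)\le\eta^{1/p}Hs^2$ by Hölder's inequality. So $\tau_{s,t}\le Cas^{3-d}$, with $a=\eta^{1/p}H+\Lambda$. Now use
$$\min(s\nu,\,as^{3-d})\le a^{1/(d-2)}\nu^{(d-3)/(d-2)},\qquad a^{1/(d-2)}\le\eta^{1/d}L+\Lambda,$$
and note that $\tau_{s,t}=0$ for $t<\operatorname{dist}(x,A)$. $\square$

### 4.3 The decomposition

Cut time into blocks of length $T$. For $iT\le k<(i+1)T$, put $R_k'=\{S_{iT},\dots,S_k\}$. Define
$$\Gamma=\sum_{k<n}\partial_k\big(\gamma G*1_{R'_k}\big).$$

**Proposition 8.** *Outside an event of probability at most $3e^{-H}$, every profile $\phi$ with $\mathcal E(\phi)\le H$ satisfies*
$$\big|\gamma n-|R_n|-\Gamma-F(\phi)\big|\le C\Big(\frac{L^d}{\log n}+\frac{\sqrt{nH}}\Lambda\Big).$$

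*Proof.* Let $\mathcal P$ be adapted to $\phi$. By (3.2), summing over dyadic $s$,
$$\|G*1_{R_n}\|_\infty\le C\sum_{s\le8n}s^{2-d}\min(s^d,Hs^2,n)\le CL^2\log n.$$
Apply Lemma 6 with $K=\{0\}$, so that $e_K=\gamma\delta_0$, and sum over the cells. Since $1-e^{-u}=u-\Phi(u)$, we get
$$\gamma n-|R_n|-F_{\mathcal P}-\Gamma=\sum_{k<n}\partial_kf_k+O(\Pi L^2),\qquad f_k=\gamma G*\Big(\sum_Bw_k^B\rho_B(R_k)-1_{R_k'}\Big).$$

The functions $f_k$ depend on the future only through $\mathcal P$ and the integers $\ell_B=\ell(B)$. Indeed,
$$w_k^B=(1-\gamma/|B|)^{(\ell_B-\#\{j\le k:\,S_j\in B\})_+}.$$
These data have at most $\exp(C\eta^{-1}\log^3n)\le e^H$ possible values. For each fixed value, the displayed formulas define adapted functions, and (4.1) applies. By a union bound and Lemma 5, it remains to show that
$$\sum_{k<n}|\nabla f_k|(S_k)^2\le v:=C\Big(\frac n{\Lambda^2}+\frac{L^{d+2}}{\log^2n}\Big)\tag{4.5}$$
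outside an event of probability $e^{-H}$ that does not depend on $\phi$.

If $d=3$, Lemma 7 bounds each term by $C\eta^{2/d}L^2\log^4n+\Pi$. Since $n\le L^d$ and $\eta^{2/d}=\log^{-8}n$, (4.5) follows.

Let $d\ge4$. Call a site *bad* if $\mu>T^{-2}$ there, or if it lies within distance $T$ of a cell of side less than $T$. By (4.4) and (3.2), the walk spends time at most $\Pi L^d$ at bad sites. Write $f_k=f_k'+f_k''$, where
$$f_k'=\gamma G*\Big(\sum_Bw_k^B\rho_B(R'_k)-1_{R_k'}\Big),\qquad f_k''=\gamma G*\sum_Bw_k^B\rho_B(R_k\setminus R_k').$$

*The current block.* We always have $|\nabla f_k'|\le CT$. If $S_k$ is not bad, every cell $B$ meeting $R_k'$ has $s_B\ge T$ and $S_k\in3B$. For such a cell, (4.3) gives
$$1-w_k^B\le\ell(B)/|B|\le C\Lambda T^{-2}.$$
Also $|\nabla G*1_B|/|B|\le CT^{1-d}$. Hence $|\nabla f_k'|(S_k)\le C\Lambda/T$ at these times, and
$$\sum_{k<n}|\nabla f'_k|(S_k)^2\le Cn\Lambda^2T^{-2}+\Pi L^d.\tag{4.6}$$

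*Earlier blocks.* For $0\le i<n/T$, set
$$X_i=\sum_{iT\le k<(i+1)T}(1+\operatorname{dist}(S_k,R_{iT}))^{-2}\in[0,T].$$
For $k$ in block $i$ we have $R_k\setminus R_k'\subset R_{iT}$. Also $2(d-3)/(d-2)\ge p-1$. Summing (4.4) over dyadic $u\in[n^{-d},1]$ gives $\sum_x\ell(x)\nu(x)^{p-1}\le CL^d\log n$. Lemma 7 therefore yields
$$\sum_{k<n}|\nabla f''_k|(S_k)^2\le C\Lambda^2\log^4n\sum_iX_i+C\eta^{2/d}L^{d+2}\log^5n+\Pi L^d.\tag{4.7}$$

We compare $\sum X_i$ with its compensator, as in [AS2, §4]. Since $e^z\le1+2z$ on $[0,1]$, the exponential supermartingale shows that, with probability at least $1-e^{-H}$,
$$\sum_iX_i\le2\sum_i\mathbb E[X_i\mid\mathcal F_{iT}]+TH.$$
This event does not depend on $\phi$. Using $\sum_{|z|\le r}G(y+z)\le Cr^dG(y)$, we have
$$\mathbb E[X_i\mid\mathcal F_{iT}]\le\frac T{r^2}+Cr^d\sum_{y\in R_{iT},\ |y-S_{iT}|\le2T}G(y-S_{iT}).$$
If $S_{iT}$ is not bad, (4.3) bounds the last sum by
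$$C\sum_{\text{dyadic }s\le4T}s^{2-d}(T^{-2}s^d+\Lambda s^2)\le C\Lambda\log n.$$
The conditional expectation is then at most $2T/r^2$. At most $\Pi L^d$ blocks start at a bad site, so $\sum_iX_i\le Cn/r^2+\Pi L^d$. Since $r=\Lambda^3$, (4.6) and (4.7) give (4.5). $\square$

## 5. From the profile to interlacements

Suppose now that $H\ge n^c$. Say that $\psi\ge0$ *tracks* the path if
$$|\ell(Q)-\psi^2(Q)|\le C\varepsilon Hs_Q^2\quad\text{for all cubes with }s_Q\ge\sqrt L.\tag{5.1}$$
Every profile of energy at most $H$ tracks the path.

**Proposition 9.** *Let $n^c\le N\le n^{1/d}$ and $H\asymp N^{d-2}$. Condition on events of probability at least $e^{-H/2}$. Suppose that a random $\psi$ tracks the path with probability tending to one, and that $\psi(Z_n+\lfloor N\cdot\rfloor)\to\varphi\ne0$ in $L^2_{\rm loc}$, in probability. Then the walk is a Swiss cheese of shape $\varphi$ at scale $N$.*

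*Proof.* With conditional probability tending to one, $\mathcal H\le H$ by (3.1), and $|Z_n|\le2n$ because $\varphi\neq0$.

Fix $K$ and $a\ge1$. Tile $\mathbb Z^d$ by cubes of side $s=\lfloor N/\log n\rfloor$. Let $\mathcal B_z$ be the set of tiles within distance $aN$ of $z$; there are $O(\log^dn)$ of them. For signs $\epsilon_B$, put
$$f_k=\sum_{B\in\mathcal B_z}\epsilon_Bw_k^B\,h_K*\rho_B(A_k).$$
Each $\rho_B(A_k)$ has sum zero and is bounded by $1$. It therefore contributes at most $Cs(1+\operatorname{dist}(x,B)/s)^{-d}$ to $|\nabla f_k|(x)$. Summing over the tiles,
$$|\nabla f_k|(x)\le Cs(\log\log n)(1+|x-z|/N)^{-d}.$$
On $\{\mathcal H\le H\}$, (3.2) then gives $\sum_k|\nabla f_k|(S_k)^2\le C(s\log\log n)^2HN^2$.

Each $c_k^B$ takes at most $2^{|K|}$ values. So $\pi_B=\prod_{k<n}(1-c_k^B)$ takes polynomially many values. There are thus at most $e^\Pi\le e^H$ choices of $|z|\le2n$, the signs and the $\pi_B$. For each fixed choice, the weights
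$$\min\Big\{1,\ \pi_B\Big/\prod_{j\le k}(1-c_j^B)\Big\}$$
are adapted, and they equal $w_k^B$ when $\pi_B$ is the true product. By (4.1) and a union bound, with conditional probability tending to one,
$$\Big|\sum_k\partial_kf_k\Big|\le Cs(\log\log n)HN=o(N^d)$$
for all $z$ and all signs. The error in Lemma 6 is $O(s^2)$ per tile. Hence, in probability,
$$\sum_{B\in\mathcal B_{Z_n}}\Big|\,|B\setminus A_n|-|B|\exp\Big(-\sum_{y\in K}e_K(y)\frac{\ell(B+y)}{|B|}\Big)\Big|=o(N^d).\tag{5.2}$$

By (5.1), $\ell(B+y)/|B|$ differs from $\psi^2(B+y)/|B|$ by $O(\varepsilon\log^{d-2}n)=o(1)$. So, for each fixed $y$, the step function equal to $\ell(B+y)/|B|$ on the rescaled tile $(B-Z_n)/N$ converges to $\varphi^2$ in $L^1_{\rm loc}$. Taking $y=0$ gives the first limit in the definition. Together with (5.2), this gives the second limit for $\Psi(A)=1\{A\cap K=\emptyset\}$. By inclusion–exclusion, these functions and the constants span all local $\Psi$. $\square$

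## 6. The variational problems

For $0\le\omega<\gamma$, let
$$\Theta(\omega)=\sup\{F(f)-\omega M(f):\mathcal E(f)\le1\},$$
with the mass term omitted when $\omega=0$. Truncating to $(f-\delta)_+$ shows that we may restrict the supremum to $f\in L^2$. The dilation $f(\cdot/a)$ multiplies $\mathcal E$ by $a^{d-2}$, and $F$ and $M$ by $a^d$. Hence
$$F(f)-\omega M(f)\le\Theta(\omega)\mathcal E(f)^p\quad\text{for all }f.\tag{6.1}$$
For every $\delta>0$, Sobolev's inequality gives
$$F\le\delta M+C_\delta\mathcal E^p.\tag{6.2}$$
Also $F(af)/M(af)\to\gamma$ as $a\to\infty$. So $\Theta$ is positive, finite and convex on $(0,\gamma)$, and $\Theta(\omega)\uparrow\Theta(0)$ as $\omega\downarrow0$.

If $d=3$, the functions $\delta^{1/2}f(\delta\,\cdot)$ show that $\Theta(0)=\infty$. If $d\ge4$, then $\Phi(u)\le u^p$ and $\Theta(0)=\kappa^{-p}<\infty$.

If $d=4$, the sharp Sobolev inequality is $\|\nabla f\|_2^2\ge\frac{8\pi}{\sqrt6}\|f\|_4^2$ [Ta]. We have $F(f)<\frac{\gamma^2}2\|f\|_4^4$ for $f\ne0$, and equality is approached by $\delta f(\delta\,\cdot)$ as $\delta\to0$. So $\Theta(0)$ is not attained, and
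$$\kappa=\frac18\cdot\frac{8\pi}{\sqrt6}\cdot\frac{\sqrt2}\gamma=\frac\pi{\gamma\sqrt3}.$$

**Lemma 10.** *Let $(f_j)$ be a maximizing sequence for $\Theta(\omega)$. If $\omega=0$ and $d\le4$, assume that $M(f_j)$ is bounded. Then a subsequence of translates converges to a maximizer in $\dot H^1$, and also in $L^2$ if $\omega>0$.*

*Proof.* If $\omega>0$, the masses are bounded by (6.2). As $u\to0$, $\Phi(\gamma u^2)$ is $o(u^2)$, and it is $o(u^{2p})$ when $d\ge5$. In every case, therefore,
$$F(f_j)\le o_\delta(1)+C|\{f_j>\delta\}|^{2/d},$$
where $o_\delta(1)\to0$ as $\delta\to0$, uniformly in $j$. For small $\delta$, the measure $|\{f_j>\delta\}|$ is thus bounded below.

Apply Lieb's translation lemma [LiL, Theorem 8.10] to $(f_j-\delta/2)_+$. After translations and passing to a subsequence, $f_j\to f\ne0$ weakly and almost everywhere. Put $e=\mathcal E(f)\in(0,1]$. By the Brezis–Lieb lemma [BL], each of $F$ and $\omega M$ at $f_j$ equals the sum of its values at $f$ and $|f_j-f|$, up to $o(1)$. The same is true of $\mathcal E$. So (6.1) gives $1\le e^p+(1-e)^p$, whence $e=1$.

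The convergence is therefore strong in $\dot H^1$, and $F(|f_j-f|)\to0$. The splitting now shows that $f$ is a maximizer and that $\omega M(|f_j-f|)\to0$. $\square$

**Lemma 11.** *If $0<\omega<\gamma$, or if $\omega=0$ and $d\ge5$, the maximizer $f_\omega$ is unique up to translation.*

*Proof.* A maximizer $f$ has $\mathcal E(f)=1$ and maximizes $F-\omega M-\Theta(\omega)\mathcal E^p$. Thus $u=\sqrt\gamma f(a\,\cdot)$, with $a^2=p\Theta(\omega)/(2d\gamma)$, solves
$$\Delta u+j(u)=0,\qquad j(u)=u(1-\omega/\gamma-e^{-u^2}).$$
The scaling factor $a$ is the same for all maximizers. By elliptic regularity and the maximum principle, $u$ is positive, real analytic and tends to $0$ at infinity.

For symmetry we use Lopes' reflection argument [Lo]. If a hyperplane bisects the energy of $f$, both even reflections of $f$ are maximizers. By analyticity they equal $f$. Applying this in the coordinate directions makes $f$ even about some point. Every hyperplane through that point then bisects the energy, so $f$ is radial.

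*Case $\omega>0$.* As in [EP], we use [ST, Theorem 1]. It gives at most one positive radial solution tending to $0$ if, for some $u_0>0$, we have $j\le0$ on $(0,u_0]$, while $j>0$ and $uj'/j$ is nonincreasing on $(u_0,\infty)$. Here $e^{-u_0^2}=1-\omega/\gamma$, and
$$\frac{uj'(u)}{j(u)}=1+\frac{2u^2}{e^{u^2-u_0^2}-1}$$
is decreasing on $(u_0,\infty)$.

*Case $\omega=0$, $d\ge5$.* Uniqueness results of this type go back to [ET]; we give a direct proof. In this case only, $r$ denotes the radial variable. The function $q(u)=uj'(u)/j(u)$ decreases strictly from $3$ to $1$. We have
$$-r^{d-1}u'(r)=\int_0^rs^{d-1}j(u(s))\,ds>0.$$
Since $u$ is decreasing and lies in $L^{2p}$, $u=O(r^{-(d-2)/2})$. As $j(u)\le u^3$, a bound $u=O(r^{-a})$ with $1<a<d/3$ improves to $u=O(r^{2-3a})$. After finitely many steps the integral converges, and $u\sim cr^{2-d}$. In particular $u\in L^2$.

Put
$$x=-\frac{ru'}{(d-2)u},\qquad y=-\frac{rj(u)}{d\,u'},$$
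$$W=dy-(d-2)(1-x),\qquad V=(d-2)q(u)x-d(1-y).$$
As $r$ runs from $0$ to $\infty$, $(x,y)$ goes from $(0,1)$ to $(1,0)$. With dots denoting derivatives in $\log r$, we have $\dot x=xW$ and $\dot y=-yV$. The quantity $P=r^{d-1}u|u'|(x+y-1)$ vanishes at both ends, and
$$\dot P=r^{d-1}u|u'|\,xy\,\big(d+2-(d-2)q(u)\big).$$
The last factor is strictly decreasing in $r$, so $P>0$. Thus $x+y>1$ and $W>2y>0$. We can therefore use $x\in(0,1)$ as the variable:
$$y'(x)=\Upsilon:=-\frac{yV}{xW},\qquad(\log u)'(x)=-\frac{d-2}W.$$
On $\{x+y>1\}$, $\Upsilon$ is strictly increasing in $u$, and $W$ is increasing in $y$. Moreover,
$$\partial_y\Upsilon=-\frac{d\,y}{xW}+\frac{(d-2)(1-x)V}{xW^2}.$$
This is negative near $(0,1)$. It is at least $-d$ near $(1,0)$ when $u$ is small, because $V\to2d-6>0$ there.

Suppose two solutions have $u_1(0)>u_2(0)$, and put $\delta(x)=y_1(x)-y_2(x)$. As long as $u_1>u_2$, we have $\delta'>k(x)\delta$, where $k$ is an average of $\partial_y\Upsilon(x,\cdot,u_2)$ between $y_2$ and $y_1$.

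If $\delta(x_0)\le0$ for a small $x_0$, then $\delta<0$ on $(0,x_0)$. Since $k<0$ there, also $\delta'>0$, which contradicts $\delta(0+)=0$. So $\delta>0$ initially. While $\delta>0$, the ratio $u_1/u_2$ increases. Both strict inequalities therefore persist on $(0,1)$. Near $x=1$ we have $\delta'>-d\,\delta$, which contradicts $\delta(1-)=0$. Hence $u_1(0)=u_2(0)$, and the solutions coincide. $\square$

**Proof of Theorem 1(a).** By (6.2), the continuity of $\Theta$ and Lemmas 10–11, the ratio
$$\beta(\omega)=F(f_\omega)/M(f_\omega)$$
is continuous on $(0,\gamma)$. It lies in $(\omega,\gamma)$, so it tends to $\gamma$ as $\omega\uparrow\gamma$. As $\omega\downarrow0$, the functions $f_\omega$ form a maximizing family for $\Theta(0)$.

If $d\le4$, then $M(f_\omega)\to\infty$, since $\Theta(0)$ is infinite or not attained. Hence $\beta(\omega)\to0$ by (6.2).

If $d\ge5$, then $f_\omega\to f_0$ up to translations. Comparing the optimality of $f_\omega$ and of $f_0$ gives $M(f_\omega)\le M(f_0)$. By Fatou's lemma, $\beta(\omega)\to F(f_0)/M(f_0)$. Call this limit $\gamma-b_c$.

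If $d\le4$ or $b<b_c$, choose $\omega$ with $\beta(\omega)=\gamma-b$, and let $\varphi_b$ be the dilate of $f_\omega$ with mass $1$. Otherwise take $\omega=0$, and let $\varphi_b$ be the dilate of $f_0$ with $F=\gamma-b$. Its mass is $(\gamma-b)/(\gamma-b_c)\le1$. In both cases $\varphi_b$ is admissible, and every admissible $f$ satisfies
$$\Theta(\omega)\mathcal E(f)^p\ge F(f)-\omega M(f)\ge\gamma-b-\omega=\Theta(\omega)\mathcal E(\varphi_b)^p.\tag{6.3}$$
So $\varphi_b$ is a minimizer. Any other minimizer has the same energy and gives equality in (6.1). By Lemma 11 it is a translate of $\varphi_b$. $\square$

The chain (6.3) and Lemma 10 also give a stability statement.

> **(S)** If $M(f_j)\le1$, $\liminf F(f_j)\ge\gamma-b$ and $\limsup\mathcal E(f_j)\le I(b)$, then suitable translates of $f_j$ converge to $\varphi_b$ in $\dot H^1$.

## 7. Proof of Theorem 1(b)

Let $N=n^{1/d}$ and $H=(4I(b)+1)N^{d-2}$. By (1.1), the conditioning event has probability at least $e^{-H/2}$. By (1.1) and (3.1), with conditional probability tending to one,
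$$\mathcal H\le(I(b)+o(1))N^{d-2}.$$
By (4.1), also $|\Gamma|\le CT\sqrt{nH}=o(n)$ with conditional probability tending to one.

Let $\phi$ be a profile of least energy. Proposition 8 gives $F(\phi)\ge(\gamma-b-o(1))n$. By (3.5), the functions $\tilde\phi(N\,\cdot)$ satisfy the hypotheses of (S) in probability. So there are centres $Z_n$ such that $\phi(Z_n+\lfloor N\cdot\rfloor)\to\varphi_b$ in $L^2_{\rm loc}$, in probability. Proposition 9 concludes the proof. $\square$

## 8. Moderate deviations

Throughout this section $d\ge4$.

### 8.1 The Gaussian term

The computation behind (4.2), without the centring term, gives for every $m$
$$\sum_{k<m}\partial_k(\gamma G*1_{R_k})=\gamma m-|R_m|+U_m,\qquad U_m=\gamma(G*1_{R_m})(S_m).\tag{8.1}$$
For $m\ge2$ we have $0\le U_m\le Cm^{2/d}$ and $\mathbb EU_m\le\sum_{k\le m}\mathbb EG(S_k)\le C\log m$. Consequently
$$0\le\mathbb E|R_m|-\gamma m\le C\log m,\qquad\mathbb EU_m^2=o(m).$$

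Let $Y$ be the variable (8.1) with $m=T$. It is centred, $|Y|\le CT$, and $\mathbb EY^2\sim\sigma^2T$. Up to an error $O(T)$, $\Gamma$ is a sum of $\lfloor n/T\rfloor$ independent copies of $Y$. If $\tau T\to0$, then $\log\mathbb Ee^{\tau Y}\sim\tau^2\sigma^2T/2$. The Gärtner–Ellis theorem gives
$$\log\mathbb P(\Gamma\ge a)\sim-\frac{a^2}{2\sigma^2n}\qquad\text{for }\sqrt n\ll a\ll n/T.\tag{8.2}$$

Let $\sqrt n\ll a=O(n^{d/(d+2)})$ and take $H=\max\{\Lambda,2a^2/(\sigma^2n)\}$. Then $L^d=O(a)$. By (3.1) and Proposition 8, outside an event of probability $e^{-H/2}$,
$$\gamma n-|R_n|=\Gamma+F(\phi)+o(a),\qquad0\le F(\phi)\le CL^d.$$
It follows that
$$\log\mathbb P(|R_n|\le\gamma n-a)\ge-(1+o(1))\frac{a^2}{2\sigma^2n}.\tag{8.3}$$
If $a\ll n^{d/(d+2)}$, then $L^d=o(a)$, and the matching upper bound holds too.

This proves Theorem 2 when $\alpha_n\to0$. In that case $H=o(\zeta^{1/p})$, so (3.2) also proves Theorem 3(a) for $\alpha=0$.

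### 8.2 The Gaussian cost and the folding cost add

We condition on a skeleton of the walk, as in [BBH], but at the much shorter time scale $T$. The skeleton essentially determines $F(\phi)$, while it says almost nothing about $\Gamma$.

**Lemma 12.** $\mathbb E\big[\mathbb E[Y\mid S_T]^2\big]=o(T)$.

*Proof.* The central limit theorem and the convergence of the variance make $Y^2/T$ uniformly integrable. So it suffices to show that $\mathbb E[\,|R_T|-\mathbb E|R_T|\mid S_T]$ is $o(\sqrt T)$ in $L^1$.

Split $[0,T]$ into pieces of length $j=2\lfloor T^{2/3}\rfloor$ and one shorter piece. The sum of the sizes of their ranges exceeds $|R_T|$ by a nonnegative amount of mean $O(T^{1/3}\log T)$. The centred size of the last range is $O(\sqrt j)$ in $L^1$.

For a full piece, put $\varpi(y)=\mathbb E[|R_j|-\mathbb E|R_j|;\,S_j=y]$. This function is symmetric, has sum zero and is supported on even sites. Let $p_t$ be the law of $S_t$. The local limit theorem [LL, §2.1] gives, for even sites $y$,
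$$\|p_t(\cdot+y)+p_t(\cdot-y)-2p_t\|_1\le C|y|^2/t.$$
So the conditional expectation of the centred size of this range has $L^1$ norm
$$\|\varpi*p_{T-j}\|_1\le\frac CT\sum_y|y|^2|\varpi(y)|\le\frac{Cj^{3/2}}T\le C.$$
There are $O(T^{1/3})$ pieces, so the total is $O(T^{1/3}\log T)$. $\square$

Let $\mathcal H^*\le\mathcal H$ be the minimum of $\mathcal H$ over all $n$-step paths with the same skeleton $(S_{iT})_{i\le n/T}$. When it is finite, let $\phi^*$ be a profile of one of these paths with energy $\mathcal H^*$. Put
$$\mathcal J=\frac{\Gamma_+^2}{2\sigma^2n}+\mathcal H^*.$$

**Lemma 13.** *(a) Let $H\ge n^c$, and let $\phi$ be a profile of the path with $\mathcal E(\phi)\le H$. Then $\phi^*$ tracks the path, and $F(\phi^*)=F(\phi)+o(L^d)$, uniformly over paths.*

*(b) If $n^c\le h\le n^{1-c}$ and $u>0$ is fixed, then $\mathbb P(\mathcal J\ge uh)\le e^{-(u-o(1))h}$.*

*Proof.* (a) Let $\ell^*$ be the local time of the path that defines $\phi^*$. The two paths stay within distance $2T$ of each other. For a cube $Q$ of side $s\ge\sqrt L$, let $Q^\pm$ be the concentric cubes of side $s\pm4T$. Then $\ell^*(Q^-)\le\ell(Q)\le\ell^*(Q^+)$. By (1.2),
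$$(\phi^*)^2(Q^+\setminus Q^-)\le CH(T/s)^{2/d}s^2\le\varepsilon Hs^2.$$
The profile inequalities for $Q^\pm$ now give (5.1).

Take $\mathcal P$ adapted to both $\phi$ and $\phi^*$, and repeat the proof of Lemma 5 for $\phi^*$. Estimate (3.3) is unchanged. Cells of side less than $\sqrt L$ contribute at most $\Pi HL=o(L^d)$ to either functional, since $\Phi(u)\le u$. On the other cells, (5.1) gives (3.4). Hence both $F(\phi^*)$ and $F(\phi)$ equal $F_{\mathcal P}+o(L^d)$.

(b) Fix $x>0$, $t\ge0$ and $q>1$. Put $a=\sqrt{2\sigma^2nxh}$ and $\tau=a/(\sigma^2n)$, so that $\tau T\to0$. Let $\chi=\mathbb E[e^{\tau Y}\mid S_T]$. Then $\chi\to1$ uniformly, and by Lemma 12,
$$\mathbb E\chi=1+(\sigma^2/2+o(1))\tau^2T,\qquad\mathbb E(\chi-1)^2=o(\tau^2T).$$
Hence $\log\mathbb E\chi^q=q(\sigma^2/2+o(1))\tau^2T$.

Given the skeleton, the blocks are independent and $\mathcal H^*$ is determined. The inequalities of Markov and Hölder, followed by (3.1), give
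$$\begin{aligned}\mathbb P(\Gamma\ge a,\ \mathcal H^*\ge th)&\le e^{-\tau a+o(1)}(\mathbb E\chi^q)^{n/(qT)}\,\mathbb P(\mathcal H\ge th)^{1-1/q}\\&\le\exp\big(-(x+(1-1/q)t-o(1))h\big).\end{aligned}$$
Let $q\to\infty$ after $n\to\infty$. For any $\delta>0$, the event $\{\mathcal J\ge uh\}$ is covered by $\{\mathcal H\ge(u-\delta)h\}$ and finitely many events of the above form with $x+t\ge u-\delta$. This proves (b). $\square$

### 8.3 Proof of Theorem 2

Passing to subsequences and using §8.1, we may assume $\alpha_n\to\alpha\in(0,\infty]$. Put $h=\zeta^{1/p}$. We must show that $-\log\mathbb P(E_n)\sim\kappa J(\alpha)h$.

**Lower bound.** Let $x$ be a minimizer for $J(\alpha)$, and fix $\delta>0$. Choose $f$ with $M(f)=1$ and $\mathcal E(f)\le(\kappa+\delta)F(f)^{1/p}$. With $\beta=F(f)$, we have $I(\gamma-\beta)\le(\kappa+\delta)\beta^{1/p}$. Let $m=\lceil(x+\delta)\zeta/\beta\rceil=o(n)$. By (1.1),
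$$\log\mathbb P\big(|R_m|\le\gamma m-(x+\delta)\zeta\big)\ge-(\kappa+\delta+o(1))(x+\delta)^{1/p}h.$$
Independently, require the last $n-m$ steps to have a range of size at most $\gamma(n-m)-(1-x)\zeta$. If $\alpha<\infty$, then $x<1$, and by (8.3) this has probability at least $\exp(-(\kappa\alpha(1-x)^2+o(1))h)$. If $\alpha=\infty$, then $x=1$ and the probability tends to $1/2$. The two events together imply $E_n$. Now let $\delta\to0$.

**Upper bound.** Take $H=(4\kappa+1)h$. Let $\mathcal G_n$ be the event that $\mathcal H\le H$ and that the conclusion of Proposition 8 holds. Then $\mathbb P(\mathcal G_n^c)\le e^{-H/2}$, which is negligible. Put $X=F(\tilde\phi^*)/\zeta$. On $E_n\cap\mathcal G_n$, Lemma 13(a), (3.5) and the definition of $\kappa$ give
$$X+\Gamma_+/\zeta\ge1-o(1),\qquad\mathcal H^*\ge\mathcal E(\tilde\phi^*)\ge\kappa hX^{1/p}.\tag{8.4}$$
Therefore
$$\frac{\mathcal J}{\kappa h}\ge\alpha_n(\Gamma_+/\zeta)^2+X^{1/p}\ge J(\alpha)-o(1).\tag{8.5}$$
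Lemma 13(b) gives the upper bound. $\square$

### 8.4 Proof of Theorem 3

The case $\alpha=0$ was treated in §8.1. Let $\alpha>0$, $\alpha\ne\alpha_c$, and keep the notation of §8.3. By Theorem 2 and Lemma 13(b), with conditional probability tending to one, $\mathcal G_n$ holds and $\mathcal J\le(\kappa J(\alpha)+o(1))h$. Since $x_\alpha$ is the unique minimizer, (8.4) and (8.5) force
$$F(\tilde\phi^*)/\zeta\to x_\alpha,\qquad\mathcal H^*/h\to\kappa x_\alpha^{1/p}\tag{8.6}$$
in probability.

(a) If $\alpha<\alpha_c$, then $\mathcal H^*=o(h)$. By (5.1) and (1.2), $\ell(Q)\le C(\mathcal H^*+\varepsilon H)s_Q^2=o(hs_Q^2)$ for all the cubes in question.

(b) Put $N=(x_\alpha\zeta)^{1/d}$. By (8.4) and (8.6), the functions $\tilde\phi^*(N\,\cdot)$ have $F\to1$ and $\mathcal E\to\kappa$. By Lemmas 10 and 11 with $\omega=0$, suitable translates converge to $\varphi_*$ in $\dot H^1$. Since $\phi^*$ tracks the path, (3.5) and Proposition 9 give the claim.

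(c) Put $y=x_\alpha\zeta$ and $u_n=y^{-1/4}\tilde\phi^*$. By (8.4) and (8.6),
$$\mathcal E(u_n)\to\kappa,\qquad\frac{\gamma^2}2\int u_n^4\ge\frac{F(\tilde\phi^*)}y\to1.$$
So $(u_n)$ is an extremizing sequence for the sharp Sobolev inequality on $\mathbb R^4$. By Lions' theorem [Li] and the classification of the extremals, a normalized nonnegative extremizing sequence converges in $\dot H^1$, after translations and energy-preserving dilations, to a multiple of $(1+|x|^2)^{-1}$. Thus there are $Z_n$ and $\lambda_n$ with
$$v_n=\lambda_nu_n(Z_n+\lambda_n\cdot)\to U=\frac c{1+|x|^2}\quad\text{in }\dot H^1,\qquad\frac{\gamma^2}2\int U^4=1.$$
Since $\int(1+|x|^2)^{-4}dx=\pi^2/6$, we have $c^2=\sqrt{12}/(\pi\gamma)$.

With $\varrho_n=\sqrt y/\lambda_n^2$, we have $\tilde\phi^*(Z_n+\lambda_n\cdot)^2=\varrho_nv_n^2$. Hence
$$\varrho_n^{-2}\int\Phi(\gamma\varrho_nv_n^2)=F(\tilde\phi^*)/y\to1.$$
The function $\Phi(u)/u^2$ decreases strictly from $1/2$. If $\varrho_n\ge\varrho>0$, the left side is therefore at most $\varrho^{-2}\int\Phi(\gamma\varrho U^2)+o(1)$, which stays below $1$. So $\varrho_n\to0$.

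Next,
$$n\ge M(\tilde\phi^*)=(y/\varrho_n)M(v_n).$$
Since $U\notin L^2(\mathbb R^4)$, Fatou's lemma gives $M(v_n)\to\infty$. So $\varrho_n\gg\zeta/n$.

Finally, $\lambda_n\gg\zeta^{1/4}\asymp L$, so (5.1) applies to cubes of side $\lfloor\delta\lambda_n\rfloor$ for any fixed $\delta>0$. Its error is $O(\varepsilon H\lambda_n^2)=o(\varrho_n\lambda_n^4)$. The squared interpolation error in (3.5) is $O(H)$, which is also $o(\varrho_n\lambda_n^4)$. Since $v_n^2\to U^2$ in $L^1_{\rm loc}$, approximating $g$ by step functions gives the stated limit. $\square$
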